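\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bI}{\overline I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Concentration at the critical mass for PKS--NS system]{On the infinite-time blow-up at the critical mass for the 2D Patlak--Keller--Segel--Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the planar Patlak--Keller--Segel--Navier--Stokes system with the friction force $n\nabla c$ are known to be global at the critical mass $8\pi$. In this paper, we determine their large-time behaviour.
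It is proved that every solution with mass $8\pi$, finite second moment and finite kinetic energy blows up in infinite time, without any symmetry or smallness assumption. The centred second moment tends to a limit $I_\infty>0$, and the density converges, after rescaling by $(I_\infty/(8\pi\log t))^{1/2}$, to the Liouville bubble. In particular, $\|n(t)\|_{L^\infty}\sim 64\pi\log t/I_\infty$.
The free energy approaches its minimum at the rate $t^{-1+o(1)}$.
The proof extends to the critical mass an idea of Cui--Wang--Wang--Wei: only the nonconstant part of the velocity acts on the free energy, and it suffices to make its contribution integrable in time. The new ingredients are a scale-invariant dissipation inequality at mass $8\pi$ and a two-sided localized virial estimate.
\end{abstract}

\maketitle

{\small {\bf Keywords:} Patlak--Keller--Segel--Navier--Stokes system; critical mass; infinite-time blow-up; free energy}
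\tableofcontents

\parskip4pt
\section{Introduction}

Consider the parabolic-elliptic Patlak--Keller--Segel (PKS) system in the plane,
\begin{equation}\label{pks}
\partial_tn=\Delta n-\nabla\cdot(n\nabla c),\qquad c=-\frac1{2\pi}\log|\cdot|*n .
\end{equation}
It goes back to Patlak \cite{Pa} and Keller--Segel \cite{KS}, and describes cells that diffuse and climb the gradient of a chemical which they produce. Solutions are global exactly when the mass is at most $8\pi$; see Blanchet--Dolbeault--Perthame \cite{BDP} and Wei \cite{Wei}. At the mass $8\pi$ there is a family of steady states, the \emph{bubbles}
\[
\rho_{\lambda,a}(x)=\frac{8\lambda^2}{(\lambda^2+|x-a|^2)^2},\qquad \lambda>0,\quad a\in\R^2 .
\]

The bubbles have infinite second moment, while \eqref{pks} conserves the second moment at the critical mass. Blanchet--Carrillo--Masmoudi \cite{BCM} used this to show that solutions with finite second moment concentrate to a Dirac mass in infinite time. The scale $(\log t)^{-1/2}$ was predicted by Chavanis--Sire \cite{CS}. Solutions with this scale were constructed by Ghoul--Masmoudi \cite{GM} in the radial class and by D\'avila--del Pino--Dolbeault--Musso--Wei \cite{DDDMW} without symmetry. Recently, Buseghin--Collot \cite{BC} proved that this behaviour holds for every datum of mass $8\pi$ with finite second moment. Data with heavier tails may instead converge to a bubble \cite{BCC}.

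An ambient fluid can change the picture. Kiselev--Xu \cite{KX} and Bedrossian--He \cite{BH} showed that prescribed mixing flows and shear flows suppress blow-up. For an active fluid near the 3D Couette flow, Cui--Wang--Wang--Wei \cite{CWWW} reached the sharp mass threshold. They observed that the constant part of the transverse zero-mode velocity drops out of the free-energy identity. The remaining part can be paired with the chemotactic flux, and it is square integrable in time.

In this paper, we study the Patlak--Keller--Segel--Navier--Stokes (PKS--NS) system in $\R^2$ introduced by Gong--He \cite{GH}:
\begin{equation}\label{main}
\left\{
\begin{aligned}
&\partial_tn+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),\qquad c=-\tfrac1{2\pi}\log|\cdot|*n,\\
&\partial_tu+u\cdot\nabla u+\nabla P=\Delta u+n\nabla c,\qquad \nabla\cdot u=0,\\
&(n,u)|_{t=0}=(n_{\rm in},u_{\rm in}).
\end{aligned}\right.
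\end{equation}
Here $u$ is the fluid velocity, $P$ is the pressure, and $n\nabla c$ is the force which the moving cells exert on the fluid.

Let us recall what is known about \eqref{main}. Gong--He \cite{GH} proved global existence below the mass $8\pi$. Lai--Wei--Zhou \cite{LWZ} included the critical mass, and announced the construction of particular solutions that blow up in infinite time. Wang--Wei--Zhang \cite{WWZ} obtained estimates independent of the velocity; at the critical mass they give $\|n(t)\|_{L^\infty}\le C(1+t)$. For radial solutions the system decouples. For general solutions of mass $8\pi$, to our knowledge, it was not known whether they concentrate, converge to a bubble, or spread. The obstacle, pointed out in \cite{GH,LWZ}, is that the second moment is no longer conserved and its derivative has no sign.

Our goal is to settle this question. We assume that
\begin{equation}\label{data}
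0\le n_{\rm in}\in L^\infty,\quad \int n_{\rm in}=8\pi,\quad \int|x|^2n_{\rm in}<\infty,\qquad
u_{\rm in}\in H^1,\quad \nabla\cdot u_{\rm in}=0 .
\end{equation}
The centre of mass, the centred second moment and the excess free energy are
\[
X=\frac1{8\pi}\int xn,\qquad I=\int|x-X|^2n,\qquad
\delta=\int\Big(n\log n-\frac12nc\Big)-8\pi(\log8-1).
\]
By the logarithmic Hardy--Littlewood--Sobolev inequality \cite{Be,CL}, $\delta\ge0$, with equality exactly for the bubbles. Let $I_*>0$ denote the second moment of the symmetric decreasing rearrangement of $n_{\rm in}$.

\begin{theorem}\label{thm1}
Assume \eqref{data}, and let $(n,u)$ be the global solution of \eqref{main}. Then $I(t)$ converges, as $t\to\infty$, to a limit $I_\infty\in[I_*,\infty)$. With
\[
\Lambda(t)=\Big(\frac{I_\infty}{8\pi\log t}\Big)^{\frac12},
\]
there holds
\[
\Lambda(t)^2\,n\big(t,X(t)+\Lambda(t)y\big)\longrightarrow\frac8{(1+|y|^2)^2}\qquad\text{in }L^1\cap L^\infty(\R^2).
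\]
In particular, $n(t,X(t)+\cdot)$ converges weakly to $8\pi$ times the Dirac mass at the origin, and
\[
\lim_{t\to\infty}\frac{\|n(t)\|_{L^\infty}}{\log t}=\frac{64\pi}{I_\infty}.
\]
\end{theorem}

\begin{theorem}[Relaxation rates]\label{thm2}
Assume \eqref{data}, and let $U$ be the solution of the unforced Navier--Stokes equations with datum $u_{\rm in}$. For every $\kappa>0$ and all sufficiently large $t$,
\[
t^{-1-\kappa}\le\delta(t)\le \frac{C\log^3t}{t},\qquad \|u(t)-U(t)\|_{L^2}^2\le\frac{C\log^3t}{t}.
\]
\end{theorem}

\begin{remark}[The assumptions]
The moment condition cannot be dropped, since $(\rho_{\lambda,a},0)$ is a steady solution of \eqref{main}. No size or localization condition is imposed on $u_{\rm in}$, so the kinetic energy may decay arbitrarily slowly. Velocities of infinite energy, such as those with nonzero circulation, are not covered. We do not compute $I_\infty$ from the data, and we do not describe the motion of $X(t)$.
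\end{remark}

\begin{remark}[Relation to earlier work]
For \eqref{pks}, the concentration law is due to \cite{BC}, after \cite{GM,DDDMW}. Our argument also applies with $u\equiv0$, but we claim no new law in that case. The treatment of the velocity in the free energy and the symmetrized form of the localized virial identity follow \cite{CWWW}. The bubble is selected as in Carlen's proof of stability for the logarithmic Hardy--Littlewood--Sobolev inequality \cite{Ca}. Gaussian weights of the type used in Section \ref{sec6} appear in the monotonicity formulas of \cite{Wei,WWZ}, and Section \ref{sec5} uses Schonbek's Fourier splitting \cite{Sc}.
\end{remark}

\noindent\textbf{Notations}:
\begin{itemize}
\item Integrals are over $\R^2$ unless indicated. We write $\|\cdot\|_p=\|\cdot\|_{L^p}$, $\|\cdot\|=\|\cdot\|_2$ and $\la x\ra=(1+|x|^2)^{1/2}$. The H\"older seminorm is $[\cdot]_\alpha$, and $\mathbb P$ is the Leray projection.
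\item We set $z=x-X$, $n(A)=\int_An$ and $\overline w=\frac1{8\pi}\int nw$.
\item The flux and the dissipation are $J=\nabla n-n\nabla c$ and $D=\int|J|^2/n$.
\item For densities of mass $8\pi$, $H(n|\rho)=\int n\log(n/\rho)$ and $d_H(n,\rho)=\|\sqrt n-\sqrt\rho\|$.
\item $\Xi(y)=y\log^3({\rm e}^3+1/y)$. The function $\Xi$ is increasing and $\Xi(y)/y$ is decreasing.
\item $\tau=\log t$ and $\bI(t)=\sup_{0\le s\le t}I(s)$.
\item Constants $C$ may depend on the initial data but not on $t$, and $o(1)$ refers to $t\to\infty$.
\end{itemize}

\section{Key ideas and proofs of the main theorems}\label{sec2}
We describe the strategy, collect the basic identities, and reduce the theorems to four propositions.

\subsection{Main difficulties and proof strategy}\

\paragraph{$\bullet$ \bf The free energy does not see the scale.}
In \cite{CWWW} the mass is subcritical, so a bound on the free energy bounds the entropy. At the mass $8\pi$, $\delta$ is dilation invariant and only measures the distance to the family of bubbles. The scale is selected by the second moment: a bubble of scale $\lambda$ cut off at radius $\sqrt t$ has second moment about $8\pi\lambda^2\log t$. We must therefore prove that $n$ resembles a bubble almost up to the radius $\sqrt t$, and that $I'$ is integrable.

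\paragraph{$\bullet$ \bf The velocity generated by the cells.}
Since $\int J=0$, a constant velocity does not change $\delta$. Since the bubbles are radial, an incompressible flow changes $I$ only through the deviation of $n$ from a bubble. Together with the inequality $\delta^2\le C\,\Xi(ID)$, these two cancellations give algebraic decay for $\delta$ and for the velocity generated by the cells. The contribution of this velocity to $I'$ is then integrable.

\paragraph{$\bullet$ \bf The velocity generated by the initial datum.}
For a free flow of finite energy, $t\|\nabla U\|_\infty$ belongs to $L^2(dt/t)$, but in general not to $L^1(dt/t)$. This flow acts on $I$ only through the part of the second moment located near the radius $\sqrt t$. A localized virial estimate shows that this part also belongs to $L^2(dt/t)$, so the product is integrable.

\subsection{Basic identities}
By \cite{LWZ,WWZ}, the solution is global, $u\in L^\infty_{\rm loc}([0,\infty);H^1)$, and $(n,u)$ is smooth with $n>0$ for $t>0$. Its second moment stays finite, and (see \cite{GH,LWZ})
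\begin{gather}
\frac d{dt}\Big(\delta+\frac12\|u\|^2\Big)=-D-\|\nabla u\|^2,\label{energy}\\
X'=\overline u,\qquad I'=2\int n\,z\cdot(u-\overline u).\label{moment}
\end{gather}
Thus, with $K=\delta(0)+\frac12\|u_{\rm in}\|^2$,
\begin{equation}\label{basic}
\delta(t)+\frac12\|u(t)\|^2+\int_0^t\big(D+\|\nabla u\|^2\big)\le K .
\end{equation}
Moreover,
\begin{equation}\label{flux}
\int J=0,\qquad \mathbb P(n\nabla c)=-\mathbb PJ .
\end{equation}

We use two estimates from \cite[Theorem 1.5 and its proof]{WWZ}, which hold at mass $8\pi$ for any divergence-free drift in $L^\infty_{\rm loc}H^1$. Let $n^*(s,t)$, $s>0$, be the decreasing rearrangement of $n(t)$, and let $k(s,t)=\int_0^sn^*$. First,
\begin{equation}\label{wwz}
\|n(t)\|_\infty\le8\|n_{\rm in}\|_\infty\big(1+4t\|n_{\rm in}\|_\infty\big).
\end{equation}
Second, for each $T>0$, the quantity $(2T-t)^{-1}\int_0^\infty{\rm e}^{-s/(4\pi(2T-t))}k(s,t)\,ds$ is nonincreasing for $t\in[0,T]$. Subtract it from $32\pi^2$, multiply by $2T$ and let $T\to\infty$. This shows that $\int_0^\infty(8\pi-k)\,ds=\int_0^\infty sn^*ds$ is nondecreasing in $t$. This integral is at most $\pi I(t)$, and it equals $\pi I_*$ at $t=0$. Hence
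\begin{equation}\label{lower}
I(t)\ge I_*>0 .
\end{equation}
Testing the velocity equation with $-\Delta u$ and using \eqref{flux} and \eqref{wwz}, we get
\begin{equation}\label{enstrophy}
\frac d{dt}\|\nabla u\|^2+\|\Delta u\|^2\le\|J\|^2\le C(1+t)D .
\end{equation}
Since $\|u\|_\infty^2\le C\|u\|\|\Delta u\|$, it follows that
\begin{equation}\label{uinfty}
\int_0^t\|u\|_\infty\,ds\le Ct,\qquad t\ge1 .
\end{equation}

\subsection{Decomposition of the velocity}
We write $u=U+V$, with $U$ as in Theorem \ref{thm2}. Then
\begin{equation}\label{eqV}
\partial_tV-\Delta V=-\mathbb P\big(u\cdot\nabla V+V\cdot\nabla U+J\big),\qquad V(0)=0 .
\end{equation}
By Lemma \ref{lemNS}, there is a bounded function $\varepsilon$ on $[1,\infty)$ such that
\begin{equation}\label{eps}
t\|\nabla U(t)\|_\infty+t^{\frac34}[U(t)]_{\frac12}\le\varepsilon(t),\qquad
\varepsilon(t)\to0,\qquad\int_1^\infty\varepsilon^2\,\frac{dt}t<\infty .
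\end{equation}

\subsection{Main propositions}
The first two propositions do not involve time. In them, $n$ is a smooth, positive and bounded density with mass $8\pi$, finite second moment and $\delta\le K$, and $C$ depends only on $K$.

\begin{proposition}\label{P1}
There is a bubble $\rho=\rho_{\lambda,a}$ such that
\begin{equation}\label{stab}
d_H(n,\rho)^2\le3\delta,\qquad\lambda^2+|a-X|^2\le CI,\qquad |a-X|+\int|n-\rho||x-a|\le C\sqrt I\,\delta^{\frac13}.
\end{equation}
If $w\in H^1$ is divergence free and $\xi(z)=m(|z|)z$ has Lipschitz constant at most $4$, then
\begin{equation}\label{transport}
\Big|\int n\,\xi(z)\cdot(w-\overline w)\Big|\le C\sqrt I\,\delta^{\frac13}\|\nabla w\| .
\end{equation}
\end{proposition}

\begin{proposition}\label{P2}
There holds $\delta^2\le C\,\Xi(ID)$.
\end{proposition}

From now on, $\rho=\rho_{\lambda(t),a(t)}$ is the bubble associated with $n(t)$. Only pointwise bounds on $\lambda$ and $a$ will be used.

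\begin{proposition}\label{P3}
Let $b=\sqrt I\,\delta^{1/3}\|\nabla V\|$. For all large $t$,
\begin{gather}
\delta(t)+\|V(t)\|^2+\int_{t/2}^t\big(D+\|\nabla V\|^2\big)\le\frac{C\bI(t)\tau^3}t,\label{decay}\\
\bI(t)\le Ct^{\frac1{25}},\qquad\int_t^\infty b\le Ct^{-\frac15}.\label{growth}
\end{gather}
\end{proposition}

For $\sigma>0$, we split the second moment as $I=M_\sigma+O_\sigma$, where
\[
\psi_\sigma(z)=4\sigma\big(1-{\rm e}^{-|z|^2/4\sigma}\big),\quad\varphi_\sigma=|z|^2-\psi_\sigma,\qquad
M_\sigma=\int n\psi_\sigma(z),\quad O_\sigma=\int n\varphi_\sigma(z).
\]
The function $\psi_\sigma$ increases with $\sigma$, its square root is $1$-Lipschitz, and
\begin{equation}\label{psi}
0\le\psi_\sigma\le\min\{|z|^2,4\sigma\},\qquad0\le\varphi_\sigma\le\frac{|z|^4}{8\sigma}.
\end{equation}
From \eqref{psi} and a direct integration, for $\sigma\ge\lambda^2$,
\begin{equation}\label{L}
L(\lambda,\sigma):=\int\rho_{\lambda,0}\psi_\sigma=8\pi\lambda^2\Big(\log\frac\sigma{\lambda^2}+O(1)\Big).
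\end{equation}
The triangle inequality in $L^2$ and \eqref{stab} give
\begin{equation}\label{ML}
\big|M_\sigma^{\frac12}-L(\lambda,\sigma)^{\frac12}\big|\le C\big(\sqrt{\sigma\delta}+\sqrt I\,\delta^{\frac13}\big).
\end{equation}
Finally, for large $t$ we put $R(t)=t^{1/2}\tau^{-5/2}$.

\begin{proposition}\label{P4}
The limit $I_\infty=\lim_{t\to\infty}I(t)$ exists and is finite. Moreover, $\lambda(t)^2\le C/\tau$ and $O_{R(t)^2}(t)\to0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By Proposition \ref{P4} and \eqref{lower}, $I_*\le I_\infty<\infty$. The upper bounds in Theorem \ref{thm2} then follow from \eqref{decay}. We prove the rest in three steps.

\textbf{Step 1: The scale.}
Take $\sigma=R^2$ in \eqref{ML}. Since $R^2\delta\le C\tau^{-2}$ and $M_{R^2}\to I_\infty$, we get $L(\lambda,R^2)\to I_\infty$. Now $\lambda\to0$, so $\lambda^2\log\lambda\to0$, and $\log R^2=(1+o(1))\tau$. Thus \eqref{L} and \eqref{stab} give
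\begin{equation}\label{scale}
8\pi\lambda^2\log t\to I_\infty,\qquad |a-X|/\lambda\to0 .
\end{equation}

\textbf{Step 2: Uniform convergence.}
We have $\|n-\rho\|_1\le Cd_H(n,\rho)\le Ct^{-1/2}\tau^{3/2}$, and $\|n-\rho\|_\infty\le Ct$ by \eqref{wwz}. By interpolation, $\|n-\rho\|_{4/3}\to0$. Hence $\|\nabla c\|_4\le C\|n\|_{4/3}\le C\tau^{1/4}$. Integrating \eqref{enstrophy} and using \eqref{decay} on dyadic intervals, we find $\|\nabla u\|^2\le C\tau^4$, so that $\|u\|_4\le C\tau$. Lemma \ref{lemH} now gives $[n(t)]_{1/4}\le C\tau^{9/2}$, and $\rho$ obeys the same bound. Therefore
\[
\|n-\rho\|_\infty\le C\|n-\rho\|_1^{\frac19}[n-\rho]_{\frac14}^{\frac89}\to0 .
\]
Together with \eqref{scale}, this proves Theorem \ref{thm1}.

\textbf{Step 3: The lower bound for $\delta$.}
Take $\sigma=t^{1+\kappa/2}$. Then $L(\lambda,\sigma)\to(1+\kappa/2)I_\infty$, whereas $M_\sigma\le I\to I_\infty$. By \eqref{ML}, $\sigma\delta$ is bounded from below for large $t$. This completes the proof of Theorem \ref{thm2}.
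\end{proof}

\section{A priori estimates: Proof of Proposition \ref{P1}}\label{sec3}

For a bubble $\rho=\rho_{\lambda,a}$, the potential is $c_\rho=-2\log(\lambda^2+|x-a|^2)$. We set
\[
v=c-c_\rho,\qquad\gamma=\frac{8\pi{\rm e}^c}{\int{\rm e}^c},\qquad d\omega=\frac{\rho\,dx}{8\pi},\qquad
\zeta(y)=\frac{(2y,|y|^2-1)}{1+|y|^2}.
\]
The map $x\mapsto\zeta((x-a)/\lambda)$ identifies the plane with the unit sphere minus a point. It sends $\omega$ to the normalized area and preserves the Dirichlet integral. Note that $\gamma=\rho{\rm e}^v/\int{\rm e}^vd\omega$.

\begin{lemma}\label{lem31}
Let $n\ge0$ be bounded, with mass $8\pi$ and finite first moment. For every bubble $\rho$, there holds $\operatorname{osc}v\le C(1+H(n|\rho))$ with an absolute constant $C$, and
\begin{equation}\label{identity}
\delta=H(n|\rho)-\frac12\|\nabla v\|^2=H(n|\gamma)+\mathcal J(v),
\end{equation}
where $\mathcal J(v)=\frac12\|\nabla v\|^2+8\pi\int v\,d\omega-8\pi\log\int{\rm e}^vd\omega$.
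\end{lemma}
\begin{proof}
We may take $\lambda=1$ and $a=0$. Since $n-\rho$ has mean zero, $v$ differs by a constant from $\int G(\cdot,y)(n-\rho)(y)\,dy$, where
\[
G(x,y)=-\frac1{2\pi}\log\frac{|x-y|}{\la x\ra\la y\ra}=\frac1{2\pi}\log\frac2{|\zeta(x)-\zeta(y)|}\ge0 .
\]
We have $\int{\rm e}^{2\pi G(x,y)}d\omega(y)=2$ for all $x$. The entropy inequality \eqref{ent} therefore gives $0\le2\pi\int G(x,y)n(y)\,dy\le H(n|\rho)+8\pi\log2$, and likewise for $\rho$. This bounds the oscillation.

The first identity follows from $\log\rho=c_\rho+\log8$ and $\int(n-\rho)v=\|\nabla v\|^2$. For the second one, use $H(n|\gamma)=H(n|\rho)-\int nv+8\pi\log\int{\rm e}^vd\omega$.
\end{proof}

We now choose $(\lambda,a)$ to minimize $\int\gamma\log\frac{\lambda^2+|x-a|^2}\lambda$. A minimizer exists: $\gamma$ is comparable to a bubble, so the integral tends to $\infty$ when $\lambda\to0$, $\lambda\to\infty$ or $|a|\to\infty$. The Euler--Lagrange equations are the balance condition
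\begin{equation}\label{balance}
\int{\rm e}^v\,\zeta\Big(\frac{x-a}\lambda\Big)d\omega=0 .
\end{equation}
By Lemma \ref{lemS}(ii), $\mathcal J(v)\ge\frac14\|\nabla v\|^2$. Thus Lemma \ref{lem31} yields
\begin{equation}\label{close}
\|\nabla v\|^2\le4\delta,\qquad d_H(n,\rho)^2\le H(n|\rho)\le3\delta,\qquad C^{-1}\rho\le\gamma\le C\rho .
\end{equation}

Propositions \ref{P1} and \ref{P2} are invariant under translations and mass-preserving dilations. In the rest of this section and in Section \ref{sec4}, we therefore assume that $\lambda=1$ and $a=0$.

Applying \eqref{ent} to a multiple of the indicator function of a set $A$, we get $n(A)\log(8\pi/\rho(A))\le3K+8\pi\log2$. Hence there are $r_0,R_0>0$, depending only on $K$, such that
\begin{equation}\label{tight}
n(B_{R_0})\ge4\pi,\qquad\sup_xn(B_{r_0}(x))\le4\pi .
\end{equation}
It follows that $I\ge4\pi r_0^2$ and $I\ge4\pi(|X|-R_0)_+^2$. Consequently,
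\begin{equation}\label{Ibound}
1+|X|^2+\int n\la x\ra^2\le CI .
\end{equation}
Moreover, \eqref{ent} and Lemma \ref{lemS}(i) imply
\begin{equation}\label{nphi}
\int n\phi^2\le C\|\nabla\phi\|^2\qquad\text{for }\phi\in H^1(\mathbb S^2)\text{ with }\int\phi\,d\omega=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $w\ne0$ and $W=1+|w-\int w\,d\omega|/\|\nabla w\|$. By Lemma \ref{lemS}(i), $\int{\rm e}^{3W^2/C_0}d\omega\le C$ for an absolute constant $C_0$. We claim that
\begin{equation}\label{W}
\int|n-\rho||x|W\le C\sqrt I\,\delta^{\frac13}.
\end{equation}
Let $f=n/\rho$ and $A=\{f>2\}$. The integrand of $H(n|\rho)=\int(f\log f-f+1)\rho$ controls $(f-1)^2$ outside $A$, and it controls both $1$ and $f\log f$ on $A$. Since $|x|\in L^{7/4}(\omega)$, H\"older's inequality with exponents $3,\frac74,\frac{21}2$ gives
\[
\int_{A^c}|f-1||x|W\rho\le C\Big(\int_{A^c}|f-1|^3\rho\Big)^{\frac13}\le C\delta^{\frac13}.
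\]
On $A$, we use $fs\le f\log f+{\rm e}^s$ with $s=W^2/C_0$ to obtain
\[
\int_AnW^2\le C\delta+C\rho(A)^{\frac23}\le C\delta^{\frac23}.
\]
Then \eqref{W} follows from the Cauchy--Schwarz inequality and \eqref{Ibound}. Since $W\ge1$ and $8\pi X=\int(n-\rho)x$, we have proved \eqref{stab}.

By \eqref{nphi}, $\int nW\le C$ and $|w-\overline w|\le C\|\nabla w\|W$. The flux of $w-\overline w$ through every circle vanishes, so $\int\rho\,\xi(x)\cdot(w-\overline w)=0$. Therefore
\[
\Big|\int n\,\xi(x-X)\cdot(w-\overline w)\Big|\le C\|\nabla w\|\Big(|X|\int nW+\int|n-\rho||x|W\Big),
\]
which gives \eqref{transport}.
\end{proof}

We also record the localized virial identity. For a smooth vector field $\xi$ with bounded gradient, integration by parts and symmetrization give
\begin{equation}\label{virial}
-\int J\cdot\xi=\frac1{8\pi}\iint\mathcal K_\xi(x,y)\,n(x)n(y)\,dxdy,
\end{equation}
where
\[
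\mathcal K_\xi(x,y)=\frac{\nabla\cdot\xi(x)+\nabla\cdot\xi(y)}2-2\,\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.
\]
Here we used that the mass equals $8\pi$.

\section{The dissipation inequality: Proof of Proposition \ref{P2}}\label{sec4}

We compare $n$ with its Gibbs state $\gamma$. The first lemma shows that this comparison also controls the potential.

\begin{lemma}\label{lem41}
There holds $\|\nabla v\|\le Cd_H(n,\gamma)$.
\end{lemma}
\begin{proof}
Subtracting a constant, we assume that $\int v\,d\omega=0$. Then $|v|\le C$. For $\phi\in H^1(\mathbb S^2)$ with mean zero, \eqref{close} and \eqref{nphi} give
\begin{equation}\label{weak}
\Big|\int\nabla v\cdot\nabla\phi-\int(\gamma-\rho)\phi\Big|=\Big|\int(n-\gamma)\phi\Big|\le Cd_H(n,\gamma)\|\nabla\phi\| .
\end{equation}
If the lemma fails, there is a sequence $n_j$ with $d_H(n_j,\gamma_j)=o(\|\nabla v_j\|)$. Along a subsequence, $v_j\to v_\infty$ weakly in $H^1(\mathbb S^2)$ and strongly in every $L^p(\omega)$, $p<\infty$. The limit satisfies \eqref{balance}. By \eqref{weak}, $\gamma_\infty=\rho{\rm e}^{v_\infty}/\int{\rm e}^{v_\infty}d\omega$ solves $-\Delta\log\gamma_\infty=\gamma_\infty$, so it is a bubble by Lemma \ref{lemS}(iii). Applying \eqref{identity} to this bubble gives $\mathcal J(v_\infty)=0$. Hence $v_\infty=0$ by Lemma \ref{lemS}(ii).

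Let $\tilde v_j=v_j/\|\nabla v_j\|$. We have $\gamma_j/\rho-1=v_j+O(v_j^2+\int v_j^2d\omega)$, and $v_j\tilde v_j\to0$ in $L^2(\omega)$. Thus
\[
\frac{\gamma_j/\rho-1}{\|\nabla v_j\|}-\tilde v_j\to0\qquad\text{in }L^2(\omega).
\]
By \eqref{balance}, the projection of $\tilde v_j$ onto the first spherical harmonics tends to zero. The eigenvalues of $-\Delta\phi=\mu\rho\phi$ on the sphere are $l(l+1)/2=0,1,3,\dots$, so $\int\rho\tilde v_j^2\le\frac13+o(1)$. However, \eqref{weak} with $\phi=v_j$ gives $\int\rho\tilde v_j^2\to1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Since $\delta\le K$, we may assume that $ID$ is smaller than a constant depending on $K$. Then $D$ is small by \eqref{Ibound}, and $I\le1/D$. If $D=0$, then $n=\gamma$ and $\delta=0$ by Lemma \ref{lem41} and \eqref{identity}. Otherwise, let
\[
g=n/\gamma,\qquad r=D^{-\frac14}\ge4\max\{R_0,1\}.
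\]
Since $D=4\int\gamma|\nabla\sqrt g|^2$, \eqref{close} gives
\begin{equation}\label{grad}
\int\la x\ra^{-4}|\nabla\sqrt g|^2\le CD .
\end{equation}
In particular, $\la x\ra^{-2}\sqrt g$ is bounded in $H^1(\R^2)\subset L^4(\R^2)$, and so $\|n\|\le C$.

\textbf{Step 1: The inner region.}
Let $g_1\le C$ be the mean of $\sqrt g$ over $B_1$, and let $\phi=\sqrt g-g_1$. We use $\nabla\cdot(x\la x\ra^{-6})=(2-4|x|^2)\la x\ra^{-8}$ and integrate by parts. The boundary term has a favourable sign, so
\[
\int_{B_r}\phi^2\,\frac{4|x|^2-2}{\la x\ra^8}\le2\int_{B_r}\frac{|\phi||\nabla\phi|}{\la x\ra^5}.
\]
With the Poincar\'e inequality on $B_1$ and \eqref{grad}, this yields $\int_{B_r}\phi^2\la x\ra^{-6}\le CD$. Since $r^2D=r^{-2}=\sqrt D$, we deduce that
\begin{equation}\label{inner}
\int_{B_r}\phi^2\gamma\le C\sqrt D,\qquad n(B_r\setminus B_{r/4})\le C\sqrt D,\qquad\int_{B_r}n|x|^2\le C\log r .
\end{equation}

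\textbf{Step 2: The outer mass.}
In \eqref{virial}, take $\xi=\chi(|x|/r)x$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. By \eqref{inner}, $|\int J\cdot\xi|\le C\sqrt{D\log r}$. The kernel $\mathcal K_\xi$ is bounded by an absolute constant. It vanishes on $B_{r/4}\times B_{r/4}$ and on $B_r^c\times B_r^c$. For $x\in B_{r/4}$ and $y\in B_r^c$,
\[
\mathcal K_\xi(x,y)=1-2\,\frac{x\cdot(x-y)}{|x-y|^2}\ge\frac13 .
\]
Apart from the symmetric pairs, all other pairs have a point in $B_r\setminus B_{r/4}$. Thus \eqref{tight} and \eqref{inner} give
\[
n(B_r^c)\le C\sqrt{D\log r}.
\]
Also $\gamma(B_r^c)\le C\sqrt D$, and $|n(B_r)^{1/2}-g_1\gamma(B_r)^{1/2}|\le CD^{1/4}$ by \eqref{inner}. Hence $|g_1-1|\le CD^{1/4}$, and
\begin{equation}\label{hel}
d_H(n,\gamma)^2\le C\sqrt{D\log r}.
\end{equation}

\textbf{Step 3: The entropy.}
We pass from $d_H$ to $H$ by truncation, as in \cite{WS}. For $\ell\ge1$, considering the cases $g\le{\rm e}^\ell$ and $g>{\rm e}^\ell$, one has
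\[
g\log g-g+1\le C\ell(\sqrt g-1)^2+C{\rm e}^{-\ell/6}g^{\frac43}.
\]
By H\"older's inequality and \eqref{Ibound},
\[
\int\gamma g^{\frac43}\le C\int n^{\frac23}\big(n\la x\ra^2\big)^{\frac23}\le C\|n\|^{\frac23}I^{\frac23}\le CD^{-\frac23}.
\]
Taking $\ell=12\log(1/D)$ and using \eqref{hel}, we get $H(n|\gamma)\le C\sqrt D\log^{3/2}(1/D)$. By Jensen's inequality, $\mathcal J(v)\le\frac12\|\nabla v\|^2$. Therefore \eqref{identity}, Lemma \ref{lem41} and \eqref{hel} give $\delta^2\le C\,\Xi(D)$. Since $D\le CID$, the proof is complete.
\end{proof}

\section{Estimates for the modulated energy: Proof of Proposition \ref{P3}}\label{sec5}

We use the convention $\widehat f(\xi)=\int f{\rm e}^{-ix\cdot\xi}dx$.

\begin{lemma}\label{lem51}
As $t\to\infty$, the quantities $\bI(t)/t$, $\delta(t)$, $\|u(t)\|$ and $\|U(t)\|$ tend to zero.
\end{lemma}
\begin{proof}
If $f\in L^2(0,\infty)$, then $\int_0^t|f|=o(\sqrt t)$. By \eqref{moment} and \eqref{transport}, $|(\sqrt I)'|\le C\|\nabla u\|$. Thus $\bI=o(t)$ by \eqref{basic}. Next, Duhamel's formula and \eqref{flux} give
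\[
|\widehat u(t,\xi)|\le{\rm e}^{-t|\xi|^2}|\widehat u_{\rm in}(\xi)|+\int_0^t\big(\|u\|\|\nabla u\|+\sqrt{8\pi D}\big)
={\rm e}^{-t|\xi|^2}|\widehat u_{\rm in}(\xi)|+o(\sqrt t).
\]
Splitting the frequencies at $|\xi|=t^{-1/2}$, we obtain $\|u\|^2\le t\|\nabla u\|^2+o(1)$. By \eqref{basic}, $t(D+\|\nabla u\|^2)\to0$ along a sequence $t_j\to\infty$. Along this sequence $\|u\|\to0$ and $ID\to0$, so $\delta\to0$ by Proposition \ref{P2}. The monotonicity \eqref{energy} extends the convergence to all times. The same argument, without the density, applies to $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
\textbf{Step 1: The energy inequality.}
Let $E=\delta+\frac12\|V\|^2$. By \eqref{energy} and \eqref{flux}, $\delta'=-D+\int J\cdot u$. Together with \eqref{eqV}, this gives
\[
E'=-D-\|\nabla V\|^2+\int J\cdot\big(U-U(X)\big)-\int(V\cdot\nabla U)\cdot V .
\]
The constant $U(X)$ could be inserted because $\int J=0$. Using $\int|J||z|\le\sqrt{ID}$ and \eqref{eps}, we get
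\begin{equation}\label{Eineq}
tE'\le-tD-t\|\nabla V\|^2+\varepsilon\big(\sqrt{ID}+\|V\|^2\big).
\end{equation}
We claim that
\begin{equation}\label{young}
\frac32\,\delta\le\frac14\,tD+C\,\Xi(I/t).
\end{equation}
Indeed, put $y=I/t$ and $d=tD$. If $d\le y$, then $\Xi(yd)\le\Xi(y^2)\le C\,\Xi(y)^2$. If $d>y$, then $\Xi(yd)\le8d\,\Xi(y)$. In both cases \eqref{young} follows from Proposition \ref{P2}.

\textbf{Step 2: The low frequencies.}
Using $\int J=0$ once more, we have $|\widehat J(\xi)|\le|\xi|\sqrt{ID}$. Hence \eqref{eqV} gives $|\widehat V(t,\xi)|\le C|\xi|\,tZ(t)$, where
\[
Z(t)=\frac1t\int_0^t\Big((\|u\|+\|U\|)\|V\|+\sqrt{ID}\Big)ds .
\]
Splitting the frequencies at $|\xi|^2=2/t$, we find
\begin{equation}\label{split}
\|V\|^2\le\frac t2\|\nabla V\|^2+C_1Z^2 .
\end{equation}
Since $\sqrt{ID}=\sqrt{I/t}\sqrt{tD}$, Lemma \ref{lem51} yields
\begin{equation}\label{Zineq}
t(Z^2)'\le-2Z^2+o(1)\big(Z^2+\|V\|^2+tD\big).
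\end{equation}

\textbf{Step 3: Decay.}
Let $\mathcal G=E+(2C_1+2)Z^2$. Combining \eqref{Eineq}--\eqref{Zineq}, we obtain for $t\ge t_1$, with $t_1$ large,
\[
t\mathcal G'+\frac32\,\mathcal G+\frac t2\big(D+\|\nabla V\|^2\big)\le C\,\Xi(I/t).
\]
Let $Y(t)=\bI(t)/t$. For $s\le t$, we have $\Xi(I(s)/s)\le(t/s)\,\Xi(Y(t))$. Multiply the last inequality by $t^{1/2}$ and integrate from $t_1$. By \eqref{lower}, the initial term is at most $Ct^{3/2}\,\Xi(Y(t))$. Hence, for $t\ge2t_1$,
\begin{equation}\label{XiY}
E(t)+\int_{t/2}^t\big(D+\|\nabla V\|^2\big)\le C\,\Xi(Y(t)).
\end{equation}
As $Y\ge I_*/t$, this implies \eqref{decay}.

\textbf{Step 4: Growth of the second moment.}
By \eqref{moment}, \eqref{transport} and \eqref{eps}, $|I'|\le2\varepsilon I/t+Cb$. For $s\in[t/2,t]$ we have $Y(s)\le2Y(t)$. Therefore \eqref{XiY} and the Cauchy--Schwarz inequality give
\begin{equation}\label{bint}
\int_{t/2}^tb\le C\sqrt{t\bI}\;\Xi(Y)^{\frac56}\le C\bI\,Y^{\frac14}.
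\end{equation}
Since $\varepsilon\to0$ and $Y\to0$, we obtain $\bI(t)\le\bI(t/2)+o(1)\bI(t)$. Iteration gives $\bI(t)\le Ct^{1/25}$. The right-hand side of \eqref{bint} is then at most $Ct^{-1/5}$, and a dyadic summation proves \eqref{growth}.
\end{proof}

\section{Estimates for the second moment: Proof of Proposition \ref{P4}}\label{sec6}

By Proposition \ref{P3}, $R^2\delta\le C\bI\tau^{-2}$. Thus \eqref{ML} gives $L(\lambda,R^2)\le C\bI$. Since $\lambda^2\le C\bI\le Ct^{1/25}$, we infer from \eqref{L} that, for large $t$,
\begin{equation}\label{lam}
\lambda^2\le C\bI/\tau .
\end{equation}
A bubble has first moment $C\lambda$ about its centre, and $\delta$ decays algebraically. Hence \eqref{stab} yields
\begin{equation}\label{m1}
m_1(t)^2:=\Big(\int n|z|\Big)^2\le\frac{C\bI(t)}{\log(2+t)},\qquad t\ge0 .
\end{equation}

\subsection{The localized virial estimate}
For large $t$, define
\[
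\eta(t)=\frac{\log\tau}\tau+\int_1^t\varepsilon(s)\Big(\frac st\Big)^{\frac14}\frac{ds}s .
\]
By \eqref{eps} and Young's convolution inequality in the variable $\tau$,
\begin{equation}\label{eta}
\eta(t)\to0,\qquad\int^\infty\eta^2\,\frac{dt}t<\infty .
\end{equation}

\begin{lemma}\label{lem61}
For all large $t$ and all $\sigma\ge R(t)^2$,
\[
|O_\sigma(t)-O_{\sigma+t}(0)|\le C\bI(t)\eta(t).
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: The kernel.}
Write $\varphi_\sigma(z)=\phi(|z|^2)$. Then
\[
\phi'(p)=1-{\rm e}^{-p/4\sigma},\qquad0\le\phi''\le\frac1{4\sigma},\qquad\partial_\sigma\phi=4p\phi''-4\phi' .
\]
Let $p=|x|^2\ge q=|y|^2$. For $\xi=\nabla\varphi_\sigma$, a direct calculation gives
\begin{align*}
\mathcal K_\xi(x,y)&=2p\phi''(p)+2q\phi''(q)-2\big(\phi'(p)-\phi'(q)\big)\frac{p-q}{|x-y|^2}\\
&=\frac12\partial_\sigma\varphi_\sigma(x)+\frac12\partial_\sigma\varphi_\sigma(y)+\mathcal R(x,y),
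\end{align*}
where
\[
\mathcal R(x,y)=4\phi'(q)+4\big(\phi'(p)-\phi'(q)\big)\frac{y\cdot(y-x)}{|x-y|^2}.
\]
Since $p-q\le(|x|+|y|)|x-y|$, we have $|\mathcal R|\le3|x||y|/\sigma$. By symmetry, this bound holds for all $x\ne y$.

Let $T=t+\sigma$. We differentiate $O_{T-s}(s)$, using $X'=\overline u$ and \eqref{virial} in the variable $z$. The terms containing $\partial_\sigma\varphi_\sigma$ cancel, and we obtain
\begin{equation}\label{dO}
\Big|\frac d{ds}O_{T-s}(s)\Big|\le\frac{Cm_1(s)^2}{T-s}+\Big|\int n\,\nabla\varphi_{T-s}(z)\cdot(u-\overline u)\Big| .
\end{equation}
By \eqref{m1} and $\sigma\ge t\tau^{-5}$, the integral of the first term over $[0,t]$ is at most $C\bI(t)\tau^{-1}\log\tau$.

\textbf{Step 2: The velocity.}
The field $\nabla\varphi_{T-s}$ is radial, has Lipschitz constant at most $4$, and satisfies
\[
|\nabla\varphi_{T-s}(z)|\le2|z|\min\Big\{1,\frac{|z|^2}{4(T-s)}\Big\}.
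\]
For $s\le t^{1/4}$, this is at most $Ct^{-1/2}|z|^2$. By \eqref{uinfty}, these times contribute at most $C\bI(t)t^{-1/4}$.

For $t^{1/4}\le s\le t$, we split $u=U+V$. By \eqref{transport} and \eqref{growth}, the contribution of $V$ is at most $Ct^{-1/20}$. It remains to treat $U$. If $s\le t/2$, we use
\[
|\nabla\varphi_{T-s}|\le Ct^{-\frac14}|z|^{\frac32},\qquad|U-\overline U|\le C\varepsilon(s)s^{-\frac34}\big(|z|^{\frac12}+I^{\frac14}\big).
\]
If $s\ge t/2$, we use $|\nabla\varphi_{T-s}|\le2|z|$ and the Lipschitz bound in \eqref{eps}. In both cases,
\[
\int n|\nabla\varphi_{T-s}||U-\overline U|\le CI(s)\,\frac{\varepsilon(s)}s\Big(\frac st\Big)^{\frac14}.
\]
Integrating \eqref{dO} over $[0,t]$ and recalling \eqref{lower}, we finish the proof.
\end{proof}

The next lemma controls the part of the second moment on which the free flow acts. With $z_0=x-X(0)$, let
\[
\theta(t)=\int n_{\rm in}|z_0|^2\min\Big\{\frac{|z_0|^2}t,\Big(\frac t{|z_0|^2}\Big)^{\frac14}\Big\}dx .
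\]
By Fubini's theorem,
\begin{equation}\label{theta}
\int_0^\infty\theta\,\frac{dt}t=5I(0).
\end{equation}

\begin{lemma}\label{lem62}
For all large $t$,
\[
\int_{|z|\ge4R}n|z|^2\min\Big\{1,\Big(\frac t{|z|^2}\Big)^{\frac14}\Big\}\le C\theta(t)+C\bI(t)\eta(t).
\]
\end{lemma}
\begin{proof}
Let $\varpi$ be the probability measure on $[t,\infty)$ with $\varpi([\sigma,\infty))=(t/\sigma)^{1/4}$. For $\sigma\ge t$, we have $\psi_\sigma\ge\psi_{R^2}$ everywhere. If $4R\le|z|\le\sqrt\sigma$, then \eqref{psi} gives $\psi_\sigma\ge\frac78|z|^2$ and $\psi_{R^2}\le\frac14|z|^2$. Hence the left-hand side is at most
\[
2\iint n\,(\psi_\sigma-\psi_{R^2})\,dx\,d\varpi(\sigma)=2\int\big(O_{R^2}(t)-O_\sigma(t)\big)d\varpi(\sigma).
\]
By Lemma \ref{lem61},
\[
O_{R^2}(t)-O_\sigma(t)\le\int n_{\rm in}\,(\psi_{2\sigma}-\psi_t)(z_0)\,dx+C\bI\eta .
\]
Finally, $\psi_{2\sigma}-\psi_t\le\min\{|z_0|^4/8t,\ |z_0|^2,\ 8\sigma\}$, and
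\[
\int\min\{|z_0|^2,8\sigma\}\,d\varpi(\sigma)\le Ct^{\frac14}|z_0|^{\frac32}.
\]
This proves the lemma.
\end{proof}

\subsection{Convergence of the second moment}
\begin{proof}[Proof of Proposition \ref{P4}]
Since $\int nz=0$, we infer from \eqref{moment}, \eqref{stab}, \eqref{transport} and \eqref{eps} that
\begin{equation}\label{Iprime}
|I'|\le2\Big|\int n\,(x-a)\cdot\big(U-U(a)\big)\Big|+\frac{C\varepsilon}t\,I\delta^{\frac13}+Cb .
\end{equation}
We split the integral at the boundary of $B=B_{5R}(a)$.

The flux of $U-U(a)$ through each circle centred at $a$ vanishes, so we may replace $n$ by $n-\rho$ on $B$. Recall that $R\,d_H(n,\rho)\le C\bI^{1/2}/\tau$. The integral over $B$ is therefore at most
\[
\frac\varepsilon t\int_B|n-\rho||x-a|^2\le\frac{C\varepsilon}t\,R\,d_H(n,\rho)\big(\sqrt I+R\,d_H(n,\rho)\big)\le\frac{C\varepsilon}t\,\frac{\bI}\tau .
\]
Outside $B$, we have $|z|\ge4R$ and $|x-a|\le2|z|$ for large $t$, because $|a-X|\to0$. By \eqref{eps},
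\[
|x-a|\,|U-U(a)|\le\frac{C\varepsilon}t\,|z|^2\min\Big\{1,\Big(\frac t{|z|^2}\Big)^{\frac14}\Big\},
\]
so Lemma \ref{lem62} applies. Since $\delta^{1/3}+\tau^{-1}\le C\eta$, \eqref{Iprime} becomes
\begin{equation}\label{final}
|I'|\le C\,\frac{\varepsilon\eta}t\,\bI+C\,\frac{\theta}t+Cb .
\end{equation}
The functions $\theta/t$ and $b$ are integrable at infinity by \eqref{theta} and \eqref{growth}. So is $\varepsilon\eta/t$, by \eqref{eps}, \eqref{eta} and the Cauchy--Schwarz inequality. Gronwall's lemma shows that $\bI$ is bounded. Then \eqref{final} shows that $I'$ is integrable, so $I$ converges.

The bound on $\lambda$ now follows from \eqref{lam}. Finally, Lemma \ref{lem61} gives $O_{R^2}(t)\le O_t(0)+C\eta(t)$, and $O_t(0)\to0$ by dominated convergence. The proof is complete.
\end{proof}

\appendix
\section{Some useful inequalities and lemmas}

For densities $n,\rho$ of mass $8\pi$ and a measurable function $G$, we use the elementary inequalities
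\begin{equation}\label{ent}
\int nG\le H(n|\rho)+8\pi\log\Big(\frac1{8\pi}\int\rho\,{\rm e}^G\Big),\qquad d_H(n,\rho)^2\le H(n|\rho).
\end{equation}
The following results are quoted from the literature.

\begin{lemma}\label{lemS}
Let $\omega$ be the normalized area on the unit sphere $\mathbb S^2\subset\R^3$. Let $\|\nabla\phi\|^2$ be the Dirichlet integral with respect to the standard area.
\begin{itemize}
\item[(i)] {\rm(Moser \cite{Mo})} If $\int\phi\,d\omega=0$ and $\|\nabla\phi\|\le1$, then $\int{\rm e}^{4\pi\phi^2}d\omega\le C$.
\item[(ii)] {\rm(Gui--Moradifam \cite{GuM})} If $\phi\in H^1(\mathbb S^2)$ and $\int{\rm e}^{\phi(\zeta)}\zeta\,d\omega(\zeta)=0$, then
\[
\log\int{\rm e}^\phi d\omega\le\frac1{32\pi}\|\nabla\phi\|^2+\int\phi\,d\omega .
\]
\item[(iii)] {\rm(Chen--Li \cite{ChL})} If $-\Delta w={\rm e}^w$ in $\R^2$ and $\int{\rm e}^w<\infty$, then ${\rm e}^w$ is a bubble.
\end{itemize}
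\end{lemma}

The last two lemmas are standard smoothing estimates.

\begin{lemma}\label{lemNS}
The function $\varepsilon(t)=C\sqrt t\,\|\nabla U(t/2)\|$ satisfies \eqref{eps} for a constant $C=C(\|u_{\rm in}\|)$.
\end{lemma}
\begin{proof}
In two dimensions, $\|\nabla U\|^2$ is nonincreasing, and its time integral is at most $\frac12\|u_{\rm in}\|^2$. This gives the last two properties in \eqref{eps}. The Navier--Stokes scaling preserves the energy, so it suffices to prove the first property at $t=1$. For $m=1,2,3$, the Gagliardo--Nirenberg inequality gives
\[
\frac d{ds}\|\nabla^mU\|^2+\|\nabla^{m+1}U\|^2\le C\|\nabla U\|^2\|\nabla^mU\|^2 .
\]
Applying this successively on subintervals of $[\frac12,1]$, we get $\|\nabla U(1)\|_{H^2}\le C\|\nabla U(\frac12)\|$. The claim follows from the Sobolev embedding and $[U]_{1/2}\le C\|\nabla U\|_4$.
\end{proof}

\begin{lemma}\label{lemH}
Let $n\ge0$ be a bounded solution of $\partial_tn=\Delta n-\nabla\cdot(nw)$ on $[t-1,t]$ with mass $8\pi$. If $\|w(s)\|_4\le B$ on this interval and $B\ge1$, then $[n(t)]_{1/4}\le CB^{9/2}$.
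\end{lemma}
\begin{proof}
We use $\|\nabla{\rm e}^{s\Delta}f\|_\infty\le Cs^{-3/4}\|f\|_4$ and $[\nabla{\rm e}^{s\Delta}f]_{1/4}\le Cs^{-7/8}\|f\|_4$. For $0<\ell\le1$, let $A=\sup_{0<s\le\ell}s\|n(t-\ell+s)\|_\infty$. Duhamel's formula between the times $t-\ell+s/2$ and $t-\ell+s$ gives $A\le C+CB\ell^{1/4}A$. If $\ell$ is a small multiple of $B^{-4}$, then $A\le C$. Duhamel's formula on $[t-\ell/2,t]$ now gives
\[
[n(t)]_{\frac14}\le C\ell^{-\frac98}+CB\ell^{-\frac78}\le CB^{\frac92}.\qedhere
\]
\end{proof}

\end{document}
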